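\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[numbers]{natbib}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\env}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Analysis of the combinatorial Hodge Laplacian on Poisson--Delaunay meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive eigenvalue and eigenvector estimates for the unweighted combinatorial Hodge Laplacian of the Poisson--Delaunay triangulation of a flat torus, in every dimension $d\ge2$ and every form degree. The limit is a Hodge Laplacian whose two halves are multiplied by deterministic effective constants. There are no spurious modes. With $n$ points, the error is of order $n^{-1/d+\varepsilon}$, which is the mesh-size up to an arbitrarily small power. The main tools are commuting quasi-interpolation operators whose bounds do not involve the shape of the cells, and a correction of these operators by discrete harmonic cochains. A curl-preserving lifting and a duality argument take the place of compactness.
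\end{abstract}

\section{Introduction}

The aim of this paper is to identify the continuum limit of the combinatorial Hodge Laplacian of a random mesh and to estimate how fast this limit is reached. Consider the Delaunay triangulation of a Poisson cloud with $n$ points on average in the unit torus of dimension $d$. Let $D_k$ be the signed incidence matrix between its $k$-simplices and its $(k+1)$-simplices. The operator $D_k^{\mathsf T}D_k+D_{k-1}D_{k-1}^{\mathsf T}$, introduced by \citet{Eckmann}, contains no geometric weights. For $d=3$ and $k=1$, its first term is the curl-curl matrix of edge elements with the mass matrices replaced by the identity. Spectra of such operators are used in data analysis (see, e.g., \citet{GS}). The same matrix defines the free gauge field with unit couplings on the random lattices of \citet{CFL}.

Spectral convergence is classical when Whitney mass matrices are used on shape-regular meshes (\citet{Dodziuk,AFW}). Both assumptions fail here. Without the mass matrices, the interpolant of a constant field is not discretely divergence-free. Moreover, the mesh contains arbitrarily flat cells and vertices of arbitrarily high degree.

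We show that there are nevertheless constants $a_0,\dots,a_d>0$, depending only on $d$, such that the $j$-th nonzero eigenvalue $\lambda_j^k$ of $D_k^{\mathsf T}D_k$ satisfies
\begin{equation}\label{eq:intro}
n^{2/d}\lambda_j^k=\frac{a_{k+1}}{a_k}\,\mu_j^k\,\big(1+O(j^{1/d}n^{-1/d+\varepsilon})\big),\qquad 1\le j\le n^{1-2d\varepsilon}.
\end{equation}
Here $\mu_j^k$ is the $j$-th eigenvalue of the Hodge Laplacian on the coexact $k$-forms of the unit torus, and $\varepsilon>0$ is arbitrary. The estimate fails with a probability smaller than any power of $1/n$.

The degrees $k=0$ and $k=d-1$ reduce to graph Laplacians. For random walks, the quenched invariance principle on Delaunay graphs is due to \citet{Rousselle}, and a general qualitative homogenization theory is given by \citet{Faggionato}. Optimal spectral rates were obtained by \citet{AV} for the fixed-radius graph of a Poisson cloud. For differential forms, \citet{Dario} proved homogenization with a small algebraic rate for uniformly elliptic random coefficients in the continuum. The work on Hodge Laplacians of point clouds by \citet{CWMK}, \citet{LWZ}, \citet{LM} and \citet{Le} concerns kernel or Vietoris--Rips constructions in which the number of neighbors diverges, so that no homogenization takes place. To our knowledge, convergence on Poisson--Delaunay meshes was open for $1\le k\le d-2$, which includes the Maxwell operator, and no rate was known in any degree.

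Our starting point is the analysis of edge elements by \citet{EG}. There, stable commuting quasi-interpolation operators that accept rough fields are combined with a curl-preserving lifting and a duality argument, and discrete compactness is never invoked. We carry this strategy over to the random mesh. Two additions are needed. The first is a set of commuting operators whose bounds depend on the number and the diameters of the cells, but not on their shape. These operators also let us compare two different meshes, which leads to concentration estimates. The second is a homotopy that corrects the quasi-interpolation operator, making it almost isometric while it still commutes.

The material is arranged as follows. The notation and the commuting operators are introduced in \S\ref{sec:prelim}. The model problem and the corrected operator are the subject of \S\ref{sec:model}. The probabilistic work is done in \S\ref{sec:corr} and leads to Theorem~\ref{th:corr}. The main results are in \S\ref{sec:dual}: Theorem~\ref{th:eigval} for the eigenvalues, Theorem~\ref{th:eigvec} for the eigenvectors, and Corollary~\ref{cor:maxwell} for the free Maxwell field.

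\section{Preliminaries}\label{sec:prelim}

We rescale so that the typical mesh-size is one. Throughout, $d\ge2$, $L$ is a large real number, $n=L^d$, and $\T=\T_L:=\R^d/(L\Z)^d$. The letters $c,C$ denote positive constants that depend only on $d$, on the mollifier fixed below, and on their subscripts.

\subsection{Functional spaces}

A $k$-form on $\T$ is written $\omega=\sum_{|I|=k}\omega_Ie^I$ with $e^I:=\dd x^I$. The $L^2$-product and the $L^2$-norm are denoted $(\cdot,\cdot)$ and $\|\cdot\|$, and $\|\cdot\|_B$ is the norm of $L^2(B)$. The adjoint of $\dd$ is $\delta$, and $\Delta:=\dd\delta+\delta\dd=-\sum_i\partial_i^2$. We let $\Delta^{-1}$ vanish on constants. Setting
\[
N(\omega):=\|\nabla\omega\|+L^{-1}\|\omega\|,
\]
we obtain from Fourier series that
\begin{equation}\label{eq:gaffney}
N(\omega)\le C(\|\dd\omega\|+\|\delta\omega\|)\quad\text{if $\omega$ has zero mean}.
\end{equation}
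We fix a smooth radial function $\rho\ge0$, supported in the unit ball $B_1$ of $\R^d$, with $\int\rho=1$. We set $S\omega:=\rho*\omega$.

\subsection{Random mesh setting}

Let $X$ be a Poisson point process of unit intensity on $\T$. A family of events indexed by $L$ holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, the complement has probability at most $C_DL^{-D}$. We write $Y\prec Z$ if, for every $\varepsilon>0$, $Y\le L^\varepsilon Z$ w.o.p. The symbol $O_\prec(Z)$ stands for a quantity whose modulus is $\prec Z$. When such a bound is stated for all forms or all cochains, the exceptional event does not depend on them.

Set $\ell:=(\log L)^2$. Let $G$ be the event on which
\begin{itemize}
\item every open ball of radius $\ell$ contains a point of $X$;
\item every unit ball contains at most $\ell$ points of $X$;
\item no sphere of radius at most $\ell$ passes through $d+2$ points of $X$.
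\end{itemize}
Poisson tail bounds and a union bound show that $G$ holds w.o.p. All our constructions are made on $G$. We write $Y\lesssim Z$ if $Y\le C\ell^CZ$ on $G$.

The \emph{cells} of the Delaunay triangulation $\calT$ are the $d$-simplices with vertices in $X$ whose open circumscribed ball contains no point of $X$. On $G$, they form a simplicial mesh of $\T$, their circumradii are less than $\ell$, and the number of simplices meeting a ball of radius $C\ell$ is $\lesssim1$. Since a cell is determined by the points in its closed circumscribed ball, the following locality property holds.
\begin{itemize}
\item[(L)] If two configurations in $G$, possibly on different tori, agree in an open set, then their meshes agree at distance more than $2\ell$ from the complement of this set. Here $\ell$ refers to the smaller torus.
\end{itemize}

We orient the simplices and denote by $x_\sigma$ the barycenter of $\sigma$. The space $\mathcal C^k$ of real $k$-cochains is equipped with the \emph{unweighted} product $(f,g):=\sum_\sigma f(\sigma)g(\sigma)$. We set $\|f\|_B^2:=\sum_{x_\sigma\in B}f(\sigma)^2$. The coboundary is denoted $\dd$ and its adjoint $\dd^*$. Forms and cochains are called coexact if they are orthogonal to all the closed ones.

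Let $\st(\sigma)$ be the union of the cells containing $\sigma$. We measure the local complexity of the mesh by
\[
\Gamma_\sigma:=1+\diam\st(\sigma)+\#\{\text{simplices }\tau:\dist(\tau,\st(\sigma))\le2\}.
\]
Then $\Gamma_\sigma\lesssim1$, and the logarithms disappear on average. To see this, we partition $\T$ into $\lceil L\rceil^d$ congruent cubes $Q_z$ with centers $z$.

\begin{Lem}[Averaged complexity]\label{lem:Gamma}
For every $m\ge1$ there is $C_m$ such that, w.o.p.,
\begin{equation}\label{eq:Gamma}
\sum_{x_\sigma\in B(x,R)}\Gamma_\sigma^m\le C_mR^d,\qquad\forall x\in\T,\ \forall R\ge L^{1/2}.
\end{equation}
\end{Lem}

\begin{proof}
Let $t_z$ be the least integer $t\ge d+2$ such that every open ball of radius $t$ centered in $B(z,4t)$ contains a point of $X$. Let $n_z:=\#(X\cap B(z,5t_z))$. The cells meeting $B(z,3t_z)$ have circumradius less than $t_z$. Hence
\[
\sum_{x_\sigma\in Q_z}\Gamma_\sigma^m\le(t_z+n_z)^{C_m}.
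\]
On $G$, we have $t_z\le\lceil\ell\rceil$ and $n_z\le C\ell^{d+1}$. Let $Y_z$ be equal to $(t_z+n_z)^{C_m}$ when these two bounds hold, and to zero otherwise. Since $\mathbb P(t_z>t)\le Ce^{-ct^d}$ for $t\le\lceil\ell\rceil$, the mean of $Y_z$ is bounded uniformly in $L$. Moreover, $Y_z$ is bounded by a power of $\ell$ and depends only on $X\cap B(z,C\ell)$.

We split the at most $CR^d$ cubes meeting $B(x,R)$ into $O(\ell^d)$ classes, in each of which the $Y_z$ are independent. By Hoeffding's inequality, $\sum Y_z$ exceeds its mean by $R^d$ with probability at most $C\ell^d\exp(-R^d\ell^{-C_m})$. We conclude with a union bound over the cube centers and the integer radii up to the diameter of $\T$.
\end{proof}

\subsection{Commuting quasi-interpolation}

Let $w_\tau$ be the Whitney form of the simplex $\tau$, and set $wf:=\sum_\tau f(\tau)w_\tau$. We recall from \cite{Whitney,Dodziuk} that $\int_\sigma wf=f(\sigma)$, that $\dd w=w\dd$, and that a constant form is the Whitney form of its integrals over the simplices. The tangential traces of $wf$ are single-valued. Hence $wf$ can be integrated over any oriented polytope, and Stokes' formula holds.

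\begin{Lem}[Shape-free bounds]\label{lem:shape}
Let $\tau$ be a $k$-face of a cell $K$, and let $P$ be a convex subset of a $k$-dimensional affine subspace. Then
\[
\int_{P\cap K}|\mathrm{tr}_P\,w_\tau|\le C,\qquad\int_K|w_\tau|\le C(\diam K)^{d-k}.
\]
\end{Lem}

\begin{proof}
The first integral is affine invariant. On the reference simplex, $w_\tau$ is bounded and the plane sections have bounded volume. The second bound follows from the first by slicing $K$ with coordinate $k$-planes.
\end{proof}

We define
\[
(\Pi\omega)(\sigma):=\int_\sigma S\omega,\qquad Wf:=Swf .
\]

\begin{Th}[Commuting operators]\label{th:commute}
We have $\dd\Pi=\Pi\dd$, $\dd W=W\dd$ and $W\Pi e^I=e^I$. There are linear maps $H:\mathcal C^{k+1}\to\mathcal C^k$ such that
\begin{equation}\label{eq:homotopy}
\Pi W-\mathrm{Id}=\dd H+H\dd .
\end{equation}
Moreover, for $k$-forms $\omega$ and for $k$-cochains $f$,
\begin{subequations}\begin{align}
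|(\Pi\omega)(\sigma)|&\le C(\diam\sigma)^k\int_{\sigma+B_1}|\omega|,\label{eq:Pi}\\
|(Wf)(x)|&\le C\sum_{\dist(K,x)\le1}(\diam K)^{d-k}\sum_{\tau\subset K}|f(\tau)|,\label{eq:W}\\
|(Hf)(\sigma)|&\le C\sum_{\dist(K,\sigma)\le2}\ \sum_{\tau\subset K}|f(\tau)|.\label{eq:H}
\end{align}\end{subequations}
\end{Th}

\begin{proof}
The first three identities follow from Stokes' formula and the properties of $w$ and $S$. The bound \eqref{eq:Pi} is immediate, and \eqref{eq:W} follows from Lemma~\ref{lem:shape}.

For $y\in\R^d$, let $P_y\sigma$ be the prism $\sigma+[0,1]y$, oriented so that $\partial P_y\sigma=(\sigma+y)-\sigma-P_y\partial\sigma$. We set
\[
(Hf)(\sigma):=\int_{\R^d}(\rho*\rho)(y)\Big(\int_{P_y\sigma}wf\Big)\dd y .
\]
Since $(\Pi Wf)(\sigma)=\int(\rho*\rho)(y)\big(\int_{\sigma+y}wf\big)\dd y$, Stokes' formula on the prisms gives \eqref{eq:homotopy}. The prisms are flat and convex, so Lemma~\ref{lem:shape} gives \eqref{eq:H}.
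\end{proof}

In \eqref{eq:W}, the number of cells $K$, their diameters, and the number of cells containing $\tau$ are all controlled by $\Gamma_\tau$. H\"older's inequality therefore yields, for $1\le q\le2$,
\begin{equation}\label{eq:Wq}
\int_{B(x,R)}|Wf|^q\le C\sum_{x_\tau\in B(x,R+C\ell)}\Gamma_\tau^C|f(\tau)|^q .
\end{equation}

We call a linear map between forms or cochains \emph{local} if it has a kernel that is $\lesssim1$ and vanishes at distances larger than $C\ell$. A simplex is located at its barycenter for this purpose. The coboundary and the maps $S,\nabla S,\Pi,W,H$ are local, and so are their adjoints and their products. Local maps have norm $\lesssim1$ in $L^2$ and in $L^\infty$.

For a function $\chi$ and a cochain $f$, we set $(\chi f)(\sigma):=\chi(x_\sigma)f(\sigma)$. If $T$ is local, the kernel of the commutator $[T,\chi]$ is that of $T$ multiplied by $\chi(y)-\chi(x)$. It is therefore $\lesssim$ the Lipschitz constant of $\chi$ on a ball of radius $C\ell$. Finally, since $W\Pi$ is local and preserves constants, the Poincar\'e inequality on such balls gives
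\begin{equation}\label{eq:approx}
\|W\Pi\omega-\omega\|\lesssim\|\nabla\omega\| .
\end{equation}

\begin{Rem}[Mollified interpolation]
The composition of the canonical interpolation with a mollifier goes back to \citet{Schoberl} and \citet{Christiansen}; see also \cite{AFW,EG}. In those works, $\Pi W$ is made close to the identity and then inverted, which requires shape-regularity. Here the homotopy \eqref{eq:homotopy} replaces the inversion.
\end{Rem}

\section{The discrete Hodge Laplacian}\label{sec:model}

\subsection{The model problem}

The combinatorial Hodge Laplacian on $\mathcal C^k$ is $\calL_k:=\dd^*\dd+\dd\dd^*$. For $0\le k\le d-1$, let $\lambda_1^k\le\lambda_2^k\le\cdots$ be the nonzero eigenvalues of $\dd^*\dd$ on $\mathcal C^k$. We set $\lambda_j^k:=\infty$ when $j$ exceeds their number. The spectrum of $\calL_k$ consists of the finite values among the $\lambda_j^k$ and the $\lambda_j^{k-1}$, and of zero, whose multiplicity is the Betti number $\binom dk$.

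\subsection{Harmonic cochains and effective coefficients}

Let $h_I$ be the component of the closed cochain $\Pi e^I$ that is orthogonal to the exact cochains. Then $\dd h_I=0$, $\dd^*h_I=0$ and $\|h_I\|\lesssim L^{d/2}$. We set
\[
E_I:=Wh_I,\qquad F_I:=\Pi^*h_I,\qquad A^k_{II'}:=L^{-d}(h_I,h_{I'}),\qquad|I|=|I'|=k .
\]
By Theorem~\ref{th:commute}, the field $E_I$ is closed with mean $e^I$. The flux $F_I$ is coclosed with mean $\sum_{I'}A^k_{II'}e^{I'}$. We introduce the potentials
\[
\psi_I:=\delta\Delta^{-1}E_I,\qquad\zeta_I:=\dd\Delta^{-1}F_I,\qquad\phi_I:=\Pi\psi_I-Hh_I,
\]
with $\psi_I=0$ and $\phi_I=0$ if $k=0$. Using \eqref{eq:homotopy} for the last identity, we obtain
\begin{equation}\label{eq:pot}
E_I=e^I+\dd\psi_I,\qquad F_I=\sum_{I'}A^k_{II'}e^{I'}+\delta\zeta_I,\qquad h_I=\Pi e^I+\dd\phi_I .
\end{equation}

\begin{Lem}[Effective coefficients]\label{lem:aL}
We have $\E[1_GA^k]=a_{k,L}\,\mathrm{Id}$, where $c\le a_{k,L}\le C$.
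\end{Lem}

\begin{proof}
The law of $X$ and the event $G$ are invariant under the reflections and the permutations of the coordinate axes. The reflections make $\E[1_GA^k]$ diagonal, and the permutations make its diagonal constant. By \eqref{eq:Pi}, \eqref{eq:Wq} and \eqref{eq:Gamma}, we have w.o.p.
\[
\|h_I\|^2\le\|\Pi e^I\|^2\le CL^d,\qquad L^d=(Wh_I,e^I)\le\|Wh_I\|_{L^1}\le CL^{d/2}\|h_I\| .
\]
Since $0\le A^k_{II}\lesssim1$, the exceptional event does not affect the bounds on the mean.
\end{proof}

\subsection{Corrected quasi-interpolation}

For a form $\omega$, we define
\begin{equation}\label{eq:J}
M\omega:=\sum_I(S\omega_I)h_I,\qquad\Phi\omega:=\sum_I(S\omega_I)\phi_I,\qquad J:=\Pi+\dd\Phi+\Phi\dd .
\end{equation}
The cochain $M\omega$ is obtained by modulating the harmonic cochains with the components of $\omega$. The operator $J$ satisfies $\dd J=J\dd$ by construction, and $J\omega$ is supported within distance $C\ell$ of the support of $\omega$.

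For a form or a cochain $v$, set $\env v(x):=\|v\|_{B(x,\ell^2)}$, so that $\|\env v\|\lesssim\|v\|$. The size of the correctors is measured by the function
\[
\Theta:=1+\sum_{k=0}^d\Big(L\,|A^k-a_{k,L}\mathrm{Id}|+\sum_{|I|=k}\big(\env{h_I}+\env{\psi_I}+\env{\zeta_I}\big)\Big).
\]

\begin{Lem}[Consistency]\label{lem:cons}
For every $k$-form $\omega$ in $H^1$ and every $f\in\mathcal C^k$, we have $\|J\omega-M\omega\|\lesssim\|\Theta\env{\nabla\omega}\|$ and
\begin{equation}\label{eq:cons}
|(J\omega,f)-a_{k,L}(\omega,Wf)|\lesssim\int_\T\Theta\Big(\big(\env{\nabla\omega}+L^{-1}\env\omega\big)\env f+\env\omega\env{\dd f}\Big).
\end{equation}
The bound \eqref{eq:cons} also holds with $M$ in place of $J$.
\end{Lem}

\begin{proof}
Set $\chi_I:=S\omega_I$. On $B(x,C\ell)$, we have $|\chi_I|\lesssim\env\omega(x)$, $|\nabla\chi_I|\lesssim\env{\nabla\omega}(x)$ and $|\phi_I|\lesssim\Theta(x)$.

(1) By \eqref{eq:pot},
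\[
M\omega-J\omega=\Big(\sum_I\chi_I\Pi e^I-\Pi\omega\Big)-\sum_I[\dd,\chi_I]\phi_I-\Phi\dd\omega .
\]
Recall that $(\Pi\omega)(\sigma)=\sum_I\int_\sigma\chi_Ie^I$. Hence each of the three terms, evaluated at $\sigma$, is $\lesssim(\Theta\env{\nabla\omega})(x)$ for all $x\in B(x_\sigma,1)$. This proves the first claim and reduces \eqref{eq:cons} to the same bound for $M$.

(2) We insert $f=\Pi Wf-\dd Hf-H\dd f$ and use $\dd^*h_I=0$ to obtain
\[
(\chi_Ih_I,f)=(\chi_IF_I,Wf)+([\Pi^*,\chi_I]h_I,Wf)-([\dd^*,\chi_I]h_I,Hf)-(\chi_Ih_I,H\dd f).
\]
The last three terms are bounded by the right-hand side of \eqref{eq:cons}. In the first term, we replace $F_I$ using \eqref{eq:pot}. The contribution of $\zeta_I$ is
\[
(\chi_I\delta\zeta_I,Wf)=(\zeta_I,\dd\chi_I\wedge Wf+\chi_IW\dd f),
\]
and it is bounded in the same way. Replacing $A^k$ by $a_{k,L}\mathrm{Id}$ costs $\lesssim L^{-1}\int\Theta\env\omega\env f$. After summing over $I$, we are left with $a_{k,L}(S\omega,Wf)$. We conclude since $|(S\omega-\omega,Wf)|\lesssim\int\env{\nabla\omega}\env f$.
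\end{proof}

\begin{Rem}[Oscillating test functions]
The cochain $M\omega$ is a discrete version of the oscillating test functions of \citet{MT}. The form $\zeta_I$ plays the role of the flux corrector; see \cite{GNO,Dario}.
\end{Rem}

\section{Estimates on the correctors}\label{sec:corr}

We prove in this section that $\|\Theta\|_{L^\infty}\prec1$. The quantity that drives the argument is
\[
\mm:=\max_I\max_\sigma|h_I(\sigma)| .
\]
The energy bound gives $\mm\lesssim L^{d/2}$. We first gain a small power of $L$. Concentration then shows that the correctors are sublinear, and this in turn improves the bound to $\mm\prec1$.

In degree zero we have $h_I=1$, so only the degrees $k\ge1$ matter for $\mm$. We say that a cochain $u$ is \emph{harmonic in $B$} if $\dd u$ and $\dd^*u$ vanish on the simplices with barycenter in $B$. Within each proof, the balls $B_R$ with $R\ge L^{1/2}$ have a common center.

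\subsection{A first pointwise bound}

Set $V:=\sum_\tau\Gamma_\tau^{3d+3}\,1_{\tau+B_1}$, where the sum is over all the simplices. Note that $V\lesssim1$.

\begin{Lem}[Caccioppoli]\label{lem:cacc}
Let $k\ge1$ and $L^{1/2}\le R\le L/20$. Let $u\in\mathcal C^k$ be harmonic in $B_{5R}$, and let $\psi\in L^2(B_{4R})$ satisfy $\dd\psi=Wu$ in $B_{4R}$. Then
\[
\|u\|_{B_R}^2\le CR^{-2}\Big(\int_{B_{4R}}V|\psi|^2+\ell^C\|u\|_{B_{5R}}^2\Big).
\]
\end{Lem}

\begin{proof}
Set $\phi:=\Pi\psi-Hu$ on $B_{3R}$. By \eqref{eq:homotopy}, $u=\dd\phi$ on $B_{5R/2}$. Let $0\le\chi\le1$ be $R^{-1}$-Lipschitz, equal to one in $B_R$ and to zero outside $B_{2R}$. Since $(u,\dd(\chi^2\phi))=0$, we have
\[
\|\chi u\|^2=-(u,[\dd,\chi^2]\phi).
\]
For the $k$-simplices $\sigma$ in $B_{5R/2}$, set $\kappa_\sigma:=R^{-1}\diam\sigma$ and $b(\sigma):=\kappa_\sigma\sum_{\tau\subset\sigma}|\phi(\tau)|$. Set $b(\sigma):=0$ elsewhere. Then
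\[
|([\dd,\chi^2]\phi)(\sigma)|\le(2\chi(x_\sigma)+\kappa_\sigma)b(\sigma),
\]
and $\kappa_\sigma|u(\sigma)|\le b(\sigma)$ on $B_{5R/2}$. Hence $\|\chi u\|^2\le2\|\chi u\|\|b\|+\|b\|^2$. It follows that
\[
\|\chi u\|^2\le C\|b\|^2\le CR^{-2}\sum_{x_\tau\in B_{3R}}\Gamma_\tau^3\phi(\tau)^2 .
\]
By \eqref{eq:Pi}, $|(\Pi\psi)(\tau)|^2\le C\Gamma_\tau^{3d}\int_{\tau+B_1}|\psi|^2$. This bound and the locality of $H$ finish the proof.
\end{proof}

\begin{Lem}[Hole filling]\label{lem:hole}
There is $\beta\in(0,1)$ such that $\mm\prec L^{\beta d/2}$.
\end{Lem}

\begin{proof}
We work on the event where \eqref{eq:Gamma} holds, for a large exponent $m$ depending only on $d$. Fix a center and an index $I$ with $|I|\ge1$, and set $\calE(R):=\|h_I\|_{B_R}^2$. Let $\theta\in(0,1)$ and $\theta^{-1}L^{1/2}\le R\le L/20$. Define $q$ and $t$ by
\[
\frac1q=\frac12+\frac1{2d},\qquad\frac1t=\frac12-\frac1{2d}=\frac1q-\frac1d .
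\]
We use the Sobolev--Poincar\'e inequality of \citet[\S4]{IL}. It states that a closed form $v$ of positive degree in $L^q(B)$, where $B$ is a ball, has a potential $\psi$ with $\|\psi\|_{L^t(B)}\le C\|v\|_{L^q(B)}$, and that $C$ is independent of $B$. We apply it to $v=Wh_I$ in $B_{4R}$.

At any point, the number of nonzero terms in $V$ is at most $\Gamma_\tau$ for each $\tau$ involved. Hence $\int_{B_{4R}}V^d\le C\sum_{x_\tau\in B_{5R}}\Gamma_\tau^C\le CR^d$. Since $\frac2t+\frac1d=1$, we infer that
\[
\int_{B_{4R}}V|\psi|^2\le CR\,\|Wh_I\|_{L^q(B_{4R})}^2 .
\]
We now use \eqref{eq:Wq} and split the sum between $B_{\theta R}$ and $B_{5R}\setminus B_{\theta R}$. H\"older's inequality and \eqref{eq:Gamma}, applied to each part, give
\[
\|Wh_I\|_{L^q(B_{4R})}^2\le C\big(\theta R\,\calE(\theta R)+R\,(\calE(5R)-\calE(\theta R))\big).
\]
By Lemma~\ref{lem:cacc}, there is $C_*\ge1$, independent of $\theta$, such that for large $L$
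\[
\calE(\theta R)\le\calE(R)\le C_*\big(\theta\calE(\theta R)+\calE(5R)-\calE(\theta R)\big)+\tfrac14\calE(5R).
\]
Taking $\theta:=1/(2C_*)$, we obtain $(C_*+\frac12)\calE(\theta R)\le(C_*+\frac14)\calE(5R)$. We iterate this inequality from $R=L/20$ down to the scale $L^{1/2}$. This gives $\calE(L^{1/2})\le CL^{-\alpha}\|h_I\|^2$ for some $\alpha\in(0,1)$ and every center. The claim follows with $\beta:=1-\alpha/d$.
\end{proof}

\subsection{Fluctuations}

We use the following moment form of the Efron--Stein inequality, which is a consequence of \citet[Thm.~2]{BBLM}. Let $Z$ be a bounded function of independent random variables, and let $Z_z$ be obtained by replacing the variable with index $z$ by an independent copy. Then, for $q\ge2$,
\begin{equation}\label{eq:ES}
\E|Z-\E Z|^q\le C_q\,\E\Big(\sum_z(Z-Z_z)^2\Big)^{q/2}.
\end{equation}

\begin{Lem}[Concentration]\label{lem:conc}
Let $\beta\in[0,1)$ and assume that $\mm\prec L^{\beta d/2}$. Let $g$ be a deterministic form in $L^2$, and let $Z$ be $1_G(E_I,g)$ or $1_G(F_I,g)$. Then $|Z-\E Z|\prec L^{\beta d/2}\|g\|$, with probability bounds that are uniform in $g$.
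\end{Lem}

\begin{proof}
On $G$, we have $Z=(h,Yg)$, where $h:=h_I$ and $Y$ is $W^*$ or $\Pi$. Let $X'$ be obtained by resampling $X\cap Q_z$, and assume that $X$ and $X'$ are both in $G$. Objects attached to $X'$ are marked with a prime. By (L), the two meshes agree outside $B(z,C\ell)$.

(1) We define maps between the two cochain complexes by
\[
(Uf')(\sigma):=\int_\sigma w'f'\quad(\sigma\in\calT),\qquad(U'f)(\sigma'):=\int_{\sigma'}wf\quad(\sigma'\in\calT').
\]
They commute with $\dd$, and they are local by Lemma~\ref{lem:shape}. Since $U\Pi'e^I=\Pi e^I$, the cochain $Uh'-h$ is exact. Since $U'^*$ commutes with $\dd^*$, the cochain $U'^*h'$ is coclosed, and so is $h$. Denoting by $P$ the orthogonal projection onto the exact cochains of $\calT$, we infer that
\begin{equation}\label{eq:sens}
Uh'-h=Py,\qquad y:=Uh'-U'^*h' .
\end{equation}
If the cells containing $\sigma$ belong to both meshes, then $w_\sigma=w'_\sigma$, and therefore
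\[
(Uh')(\sigma)=h'(\sigma)=(U'^*h')(\sigma),\qquad(Yg)(\sigma)=(Y'g)(\sigma).
\]
Thus $y$ is supported in $B(z,C\ell)$ and $|y|\lesssim\mm'$. For the same reason,
\[
|(h',Y'g)-(Uh',Yg)|\lesssim\mm'\env g(z).
\]
Since $(Uh'-h,Yg)=(y,PYg)$ by \eqref{eq:sens}, we conclude that
\[
|Z_z-Z|\lesssim\mm'\big(\env{PYg}(z)+\env g(z)\big).
\]

(2) Each resampled configuration has the law of $X$. Hence, w.o.p., all of them are in $G$ and satisfy $\mm'\le L^{\beta d/2+\varepsilon}$. The cochain $PYg$ does not depend on $z$, and $\|PYg\|\lesssim\|g\|$. Therefore
\[
\sum_z(Z-Z_z)^2\prec L^{\beta d}\|g\|^2 .
\]
In all cases $|Z|\le L^C\|g\|$, so the exceptional event is negligible in \eqref{eq:ES}. We conclude by Markov's inequality with $q$ large.
\end{proof}

\begin{Lem}[Size of the correctors]\label{lem:Theta}
Let $\beta\in[0,1)$ and assume that $\mm\prec L^{\beta d/2}$. Then $\|\Theta\|\prec L^{d/2+\beta}$. If $\beta=0$, then $\|\Theta\|_{L^\infty}\prec1$.
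\end{Lem}

\begin{proof}
Lemma~\ref{lem:conc} with $g=e^{I'}$ gives
\[
L|A^k-a_{k,L}\mathrm{Id}|\prec L^{1-(1-\beta)d/2}\le L^\beta .
\]
The terms $\env{h_I}$ are controlled by $\|h_I\|\lesssim L^{d/2}$ and $|h_I|\le\mm$. It remains to bound $\partial_i\Delta^{-1}v$, where $v$ is a component of $E_I$ or $F_I$. With $s:=L^\beta$, we write
\[
\partial_i\Delta^{-1}v=\int_0^{s^2}\partial_ie^{-t\Delta}v\,\dd t+\partial_i\Delta^{-1}e^{-s^2\Delta}v .
\]
The $L^q$-norm of the first term is at most $Cs\|v\|_{L^q}$ for $q\in\{2,\infty\}$. This is enough, since $\|v\|\lesssim L^{d/2}$ and $\|v\|_{L^\infty}\lesssim\mm$.

The value of the second term at $x$ is $(v,g_x)$, where $g_x$ is deterministic, has zero mean, and satisfies
\[
\|g_x\|^2\le L^{-d}\sum_{0\ne\xi\in\frac{2\pi}L\Z^d}|\xi|^{-2}e^{-2s^2|\xi|^2}\le Cs^{2-d}\log L .
\]
By translation invariance, $\E[1_Gv]$ is a constant function, so $\E[1_G(v,g_x)]=0$. Lemma~\ref{lem:conc} then gives $|(v,g_x)|\prec L^{\beta d/2}s^{1-d/2}=L^\beta$. The map $x\mapsto(v,g_x)$ is $L^C$-Lipschitz on $G$. A union bound over a grid of polynomial size therefore makes the estimate uniform in $x$.
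\end{proof}

\subsection{Regularity pickup}

\begin{Lem}[Large-scale regularity]\label{lem:reg}
There is $\kappa\in(0,\frac12)$ with the following property. Let $R:=L/10$ and $r:=L^{1-\kappa}$, and center the balls at the origin. Then
\[
r^{-d}\|u\|_{B_r}^2\prec R^{-d}\|u\|_{B_R}^2
\]
for all the cochains $u$ of degree $k\ge1$ that are harmonic in $B_R$.
\end{Lem}

\begin{proof}
Let $\beta$ be given by Lemma~\ref{lem:hole}, so that $\|\Theta\|\prec L^{d/2+\beta}$ by Lemma~\ref{lem:Theta}. We replace $u$ by zero outside $B_R$ and normalize it so that $\|u\|=L^{d/2}$. The form $v:=Wu$ is closed in $B_{0.9R}$, and $\|v\|\lesssim L^{d/2}$. Set
\[
\gamma:=\frac{1-\beta}{d+2},\qquad s:=L^{1-\gamma},\qquad\rho_s:=s^{-d}\rho(\cdot/s),\qquad v_s:=\rho_s*v .
\]

(1) We first show that $v_s$ is bounded. Let $x\in B_{0.8R}$ and $\eta:=\rho_s(x-\cdot)e^I$ with $|I|=k-1$. Since $J$ commutes with $\dd$, we have $(J\dd\eta,u)=(J\eta,\dd^*u)=0$. We apply \eqref{eq:cons} with $\omega=\dd\eta$ and $f=u$. The product $\env\omega\env{\dd u}$ vanishes, and $a_{k,L}\ge c$. Hence
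\[
|(\dd\eta,v)|\lesssim s^{-d-2}\|\Theta\|\|u\|\prec s^{-d-2}L^{d+\beta}=L^{-1}.
\]
This means that $|\delta v_s|\prec L^{-1}$ in $B_{0.8R}$, where we also have $\dd v_s=0$. The interior estimate for the equation $\Delta v_s=\dd(\delta v_s)$ yields
\[
\|v_s\|_{L^\infty(B_{0.4R})}\le C\big(R^{-d/2}\|v_s\|+R\|\delta v_s\|_{L^\infty(B_{0.8R})}\big)\prec1 .
\]

(2) Let $\kappa:=2\gamma/(d+2)$, so that $r^{1+d/2}=sL^{d/2}$. The radial homotopy formula gives $v_s=\dd\psi_0$ in $B_{4r}$ with $|\psi_0|\prec r$. Cartan's formula gives $v-v_s=\dd\psi_1$ in $B_{4r}$, where
\[
\psi_1(x):=-\int_{\R^d}\rho_s(y)\int_0^1\iota_yv(x+ty)\,\dd t\,\dd y,\qquad\|\psi_1\|\le s\|v\| .
\]
Thus $\|\psi_0+\psi_1\|_{B_{4r}}\prec r^{1+d/2}$. Lemma~\ref{lem:cacc}, applied at the radius $r$, gives
\[
\|u\|_{B_r}\prec r^{d/2}+r^{-1}L^{d/2}\le2r^{d/2}. \qedhere
\]
\end{proof}

\begin{Th}[Correctors]\label{th:corr}
We have $\mm\prec1$ and $\|\Theta\|_{L^\infty}\prec1$. Moreover, the limits $a_k:=\lim_{L\to\infty}a_{k,L}$ exist and are positive, and $|a_{k,L}-a_k|\le C_\varepsilon L^{-1+\varepsilon}$ for every $\varepsilon>0$.
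\end{Th}

\begin{proof}
(1) Fix $\nu\in(0,\frac12)$. Set $R_0:=L/10$ and $R_{i+1}:=(10R_i)^{1-\kappa}$. Let $i_*$ be the first index such that $R_{i_*}\le L^\nu$; it is bounded uniformly in $L$. Let $z$ be a cube center and let $i<i_*$.

We couple $X$ with a Poisson process on $\T_{10R_i}$ so that, after a translation, the two agree in $B(z,2R_i)$. By (L), the restriction of $h_I$ to $B(z,\frac32R_i)$ is w.o.p. a cochain on the second mesh that is harmonic in $B(z,R_i)$. Lemma~\ref{lem:reg} on $\T_{10R_i}$ gives
\[
R_{i+1}^{-d}\|h_I\|_{B(z,R_{i+1})}^2\prec R_i^{-d}\|h_I\|_{B(z,R_i)}^2 .
\]
Since $R_i>L^\nu$, the exceptional probabilities are smaller than any power of $1/L$. We can therefore take a union bound over $z$ and $i$. This yields $\mm^2\prec R_{i_*}^d\le L^{\nu d}$. As $\nu$ is arbitrary, $\mm\prec1$. Lemma~\ref{lem:Theta} then gives $\|\Theta\|_{L^\infty}\prec1$.

(2) Let $L'\in[L,2L]$. We couple the processes on $\T_L$ and $\T_{L'}$ so that they agree in $B(0,L/4)$, and we mark the objects attached to $\T_{L'}$ with a prime. W.o.p., the meshes agree in $B(0,L/5)$. Let $\chi(x):=L^{-d}\rho(8x/L)$, so that $\int\chi=8^{-d}$. Fix $I$ with $|I|=k$ and consider
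\[
\Sigma:=\sum_\sigma(S\chi)(x_\sigma)\,h_I(\sigma)\,h_I'(\sigma).
\]
We apply \eqref{eq:cons} for $M$ on $\T_L$, with $\omega=\chi e^I$ and with $f$ equal to $h_I'$ in $B(0,L/6)$ and to zero elsewhere. Near the support of $\chi$, we have $\dd f=0$ and $Wf=e^I+\dd\psi_I'$. Hence
\[
\Sigma=a_{k,L}\big(8^{-d}+(\delta(\chi e^I),\psi_I')\big)+O_\prec(L^{-1})=8^{-d}a_{k,L}+O_\prec(L^{-1}).
\]
Exchanging the two tori gives the same expansion with $a_{k,L'}$. Both coefficients are deterministic, so $|a_{k,L}-a_{k,L'}|\le C_\varepsilon L^{-1+\varepsilon}$. Summing over dyadic scales proves the convergence and its rate. The limit is positive by Lemma~\ref{lem:aL}.
\end{proof}

\begin{Rem}[Origin of the arguments]
Hole filling is due to \citet{Widman}. The use of Sobolev's inequality to absorb degenerate weights is found in \citet{BFO}. Combining a sensitivity estimate with regularity follows \citet{GO}, \citet{GNO} and \citet{BK}. Lemma~\ref{lem:reg} is a large-scale estimate in the spirit of \citet{AL} and \citet{AS}. In those works, the randomness is carried by the coefficients of an equation posed on a fixed space. Here resampling changes the complex itself, and this is handled by the commuting maps in \eqref{eq:sens}.
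\end{Rem}

\begin{Rem}[Values of the constants]
In degree zero, $A^0=L^{-d}\#X$, so $a_0=1$. In degree $d$, the harmonic cochain takes the value $L^d/n_d$ on each of the $n_d$ positively oriented cells, so $A^d=L^d/n_d$. In particular, $a_2=\frac12$ when $d=2$. The plain interpolant $\Pi e^I$ takes the value $|K|$ on the cell $K$, which shows why it has to be corrected.
\end{Rem}

\section{The duality argument for the eigenvalue problem}\label{sec:dual}

We equip the $k$-forms with the product $(\omega,\eta)_a:=a_k(\omega,\eta)$. The adjoint of $\dd$ for these products is $\delta_a:=(a_{k+1}/a_k)\delta$ on $(k+1)$-forms. The limit operator on $k$-forms is
\[
\bar\calL_k:=\delta_a\dd+\dd\delta_a=\frac{a_{k+1}}{a_k}\,\delta\dd+\frac{a_k}{a_{k-1}}\,\dd\delta,
\]
where the first term is absent if $k=d$ and the second if $k=0$. Let $\bar\lambda_1^k\le\bar\lambda_2^k\le\cdots$ be the eigenvalues of $\delta_a\dd$ on the coexact $k$-forms. They are the numbers $(a_{k+1}/a_k)|\xi|^2$ with $0\ne\xi\in\frac{2\pi}L\Z^d$, each $\xi$ being counted $\binom{d-1}k$ times.

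\begin{Lem}[Corrected operator]\label{lem:J}
We have $\|\Phi\omega\|+\|J\omega\|\prec\|\omega\|$ for all $\omega\in L^2$. For all $\omega\in H^1$ and all cochains $f$ of the same degree,
\begin{subequations}\begin{align}
\|J\omega-M\omega\|&\prec N(\omega),\label{eq:JM}\\
|(J\omega,f)-(\omega,Wf)_a|&\prec N(\omega)\|f\|+\|\omega\|\|\dd f\|,\label{eq:adj}\\
\big|\|J\omega\|-\|\omega\|_a\big|&\prec N(\omega).\label{eq:iso}
\end{align}\end{subequations}
\end{Lem}

\begin{proof}
By Theorem~\ref{th:corr}, $|\phi_I|\prec1$ uniformly. The $L^2$-bounds follow since $S$ and $S\dd$ are local. The bounds \eqref{eq:JM} and \eqref{eq:adj} result from Lemma~\ref{lem:cons} and Theorem~\ref{th:corr}.

Taking $f=J\omega$ in \eqref{eq:adj} and using $\dd J\omega=J\dd\omega$, we obtain
\[
\|J\omega\|^2=(\omega,WJ\omega)_a+O_\prec(N(\omega)\|\omega\|).
\]
By \eqref{eq:J} and \eqref{eq:approx},
\[
(\omega,WJ\omega)=(\omega,W\Pi\omega)+(\delta\omega,W\Phi\omega)+(\omega,W\Phi\dd\omega)=\|\omega\|^2+O_\prec(N(\omega)\|\omega\|).
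\]
We divide by $\|J\omega\|+\|\omega\|_a$ to obtain \eqref{eq:iso}.
\end{proof}

For a coexact cochain $f$, let $\xi(f)$ be the coexact part of the form $Wf$. This lifting satisfies $\dd\xi(f)=W\dd f$.

\begin{Lem}[Curl-preserving lifting]\label{lem:lift}
For all coexact cochains $f$,
\[
\|f\|\le\|\xi(f)\|_a+O_\prec(\|\dd f\|).
\]
\end{Lem}

\begin{proof}
Write $\xi:=\xi(f)$. We have $\|\xi\|\lesssim\|f\|$, and $N(\xi)\lesssim\|\dd f\|$ by \eqref{eq:gaffney}. The cochains $\dd Hf$, $\Pi(Wf-\xi)$ and $\dd\Phi\xi$ are closed, so they are orthogonal to $f$. Hence \eqref{eq:homotopy} and \eqref{eq:J} give
\[
\|f\|^2=(f,\Pi\xi)-(f,H\dd f)=(f,J\xi)-(f,\Phi W\dd f)-(f,H\dd f).
\]
The last two terms are $O_\prec(\|f\|\|\dd f\|)$. By \eqref{eq:adj}, the first one is equal to $(\xi,Wf)_a=\|\xi\|_a^2$ up to an error of the same size. The claim follows, since $x^2\le y^2+xz$ implies $x\le y+z$ for nonnegative numbers.
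\end{proof}

Our main result is the following.

\begin{Th}[Eigenvalue estimate]\label{th:eigval}
For every $\varepsilon>0$, the following bound holds with overwhelming probability:
\begin{equation}\label{eq:main}
\big|(\lambda_j^k)^{-1/2}-(\bar\lambda_j^k)^{-1/2}\big|\le L^\varepsilon,\qquad\forall j\ge1,\ \forall k\in\{0,\dots,d-1\}.
\end{equation}
\end{Th}

\begin{proof}
We drop the superscript $k$. All the bounds below are uniform in $j$.

(1) \emph{Absence of spurious modes.} Assume that $\lambda_j<\infty$; otherwise there is nothing to prove in this step. In the span of the first $j$ coexact eigencochains, we choose $f\ne0$ such that $\xi:=\xi(f)$ is orthogonal to the first $j-1$ coexact eigenforms. Let $\alpha$ be the exact $(k+1)$-form that solves the adjoint problem $\delta_a\alpha=\xi$. Then $\|\alpha\|_a\le\bar\lambda_j^{-1/2}\|\xi\|_a$, and $N(\alpha)\le C\|\xi\|_a$ by \eqref{eq:gaffney}.

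We apply \eqref{eq:adj} to $\alpha$ and to the closed cochain $\dd f$, and then we use \eqref{eq:iso}:
\begin{align*}
\|\xi\|_a^2=(\alpha,W\dd f)_a&=(J\alpha,\dd f)+O_\prec(N(\alpha)\|\dd f\|)\\
&\le\big(\bar\lambda_j^{-1/2}+O_\prec(1)\big)\|\xi\|_a\|\dd f\| .
\end{align*}
Together with Lemma~\ref{lem:lift}, this gives $\|f\|\le(\bar\lambda_j^{-1/2}+O_\prec(1))\|\dd f\|$. Since $\|\dd f\|\le\lambda_j^{1/2}\|f\|$, we obtain
\[
\lambda_j^{-1/2}\le\bar\lambda_j^{-1/2}+O_\prec(1).
\]

(2) \emph{Approximation of the exact modes.} Let $\omega$ be in the span of the first $j$ coexact eigenforms. Then
\[
N(\omega)\le C\bar\lambda_j^{1/2}\|\omega\|_a,\qquad N(\dd\omega)\le C\bar\lambda_j\|\omega\|_a .
\]
Let $f$ be the coexact part of $J\omega$, so that $\dd f=J\dd\omega$. For every closed cochain $g$, the form $Wg$ is closed and $(\omega,Wg)_a=0$. Hence \eqref{eq:adj} gives $\|J\omega-f\|\prec N(\omega)$.

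Set $\vartheta:=\frac12L^\varepsilon\bar\lambda_j^{1/2}$. By \eqref{eq:iso}, we have w.o.p.
\[
\|f\|\ge(1-\vartheta)\|\omega\|_a,\qquad\|\dd f\|\le(1+\vartheta)\bar\lambda_j^{1/2}\|\omega\|_a .
\]
If $\vartheta<1$, the map $\omega\mapsto f$ is injective, and the min-max principle gives
\[
\lambda_j^{-1/2}\ge\frac{1-\vartheta}{1+\vartheta}\,\bar\lambda_j^{-1/2}\ge\bar\lambda_j^{-1/2}-L^\varepsilon .
\]
If $\vartheta\ge1$, the rightmost expression is negative and the bound is trivial.
\end{proof}

The incidence matrices do not change when the torus is rescaled. Since $L^2\bar\lambda_j^k=(a_{k+1}/a_k)\mu_j^k$ is comparable to $j^{2/d}$, the estimate \eqref{eq:intro} follows from \eqref{eq:main}.

\begin{Th}[Eigenvector estimate]\label{th:eigvec}
Let $\bar\calL_k\omega=\lambda\omega$ with $\lambda>0$ and $\|\omega\|_a=1$, and let $\gamma\in(0,1]$. Let $Q$ be the spectral projection of $\calL_k$ associated with the eigenvalues $\lambda'$ such that $|\sqrt{\lambda'}-\sqrt\lambda|\ge\gamma\sqrt\lambda$. Then, uniformly in $\omega$, $\lambda$ and $\gamma$,
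\[
\big|\|M\omega\|-1\big|\prec\sqrt\lambda,\qquad\|QM\omega\|\prec\gamma^{-1}\sqrt\lambda .
\]
\end{Th}

\begin{proof}
Since $N(\omega)\le C\sqrt\lambda$, the first bound follows from \eqref{eq:JM} and \eqref{eq:iso}. By \eqref{eq:JM}, it suffices to prove the second bound for $J\omega$.

We work with all degrees at once and set $D:=\dd+\dd^*$ and $\bar D:=\dd+\delta_a$. We have $\omega=\omega_++\omega_-$, where $\omega_\pm:=\frac12(\omega\pm\lambda^{-1/2}\bar D\omega)$. Let $\eta$ be one of these two forms, so that $\bar D\eta=\mu\eta$ with $|\mu|=\sqrt\lambda$. Since $\dd J=J\dd$, every cochain $g$ satisfies
\[
((D-\mu)J\eta,g)=(J\eta,\dd g)-(J\delta_a\eta,g).
\]
We apply \eqref{eq:adj} to both terms. The leading parts cancel because $(\eta,W\dd g)_a=(\delta_a\eta,Wg)_a$. As $N(\eta)+\|\delta_a\eta\|\le C|\mu|$, $N(\delta_a\eta)\le C\mu^2$ and $\|\dd g\|\le\|Dg\|$, we obtain
\[
|((D-\mu)J\eta,g)|\prec|\mu|\big(\|Dg\|+|\mu|\|g\|\big).
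\]
Let $Q_\mu$ be the spectral projection of $D$ onto the eigenvalues at distance at least $\gamma|\mu|$ from $\mu$, and take $g:=(D-\mu)^{-1}Q_\mu J\eta$. The left-hand side is then $\|Q_\mu J\eta\|^2$, whereas
\[
\|Dg\|+|\mu|\|g\|\le3\gamma^{-1}\|Q_\mu J\eta\| .
\]
Hence $\|Q_\mu J\eta\|\prec\gamma^{-1}\sqrt\lambda$. Since $D^2=\calL_k$ on $\mathcal C^k$, the range of $Q$ is contained in that of $Q_\mu$ for both signs of $\mu$. Adding the two contributions finishes the proof.
\end{proof}

For a fixed positive eigenvalue of $L^2\bar\calL_k$, Theorem~\ref{th:eigval} shows that the nearby cluster of eigenvalues of $L^2\calL_k$ has the same total multiplicity. Theorem~\ref{th:eigvec} then shows that $M$ maps the eigenspace isometrically onto the discrete spectral subspace, up to an error $O_\prec(L^{-1})$.

We finish with the free gauge field. Given $X$, let $\mathsf F$ be the standard Gaussian vector in the space of exact $k$-cochains, $1\le k\le d$. For $k=2$, this is the field strength of the noncompact abelian gauge field with unit couplings. Let $\bar P$ be the orthogonal projection onto the exact forms.

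\begin{Cor}[Free Maxwell field]\label{cor:maxwell}
For all $k$-forms $g\in H^1$, the conditional law of $(W\mathsf F,g)$ given $X$ is centered Gaussian with standard deviation
\[
a_k^{-1/2}\|\bar Pg\|+O_\prec(N(g)).
\]
\end{Cor}

\begin{proof}
The standard deviation is $\|PW^*g\|$, where $P$ is the projection onto the exact cochains. For every exact cochain $f$, the form $Wf$ is exact, and \eqref{eq:adj} gives
\[
a_k(W^*g,f)=(\bar Pg,Wf)_a=(J\bar Pg,f)+O_\prec(N(g)\|f\|).
\]
The cochain $J\bar Pg$ is exact, so $\|a_kPW^*g-J\bar Pg\|\prec N(g)$. We conclude with \eqref{eq:iso}.
\end{proof}

For $g=L^{-d/2}g_0(\cdot/L)$ with $g_0$ fixed, the error is $O_\prec(L^{-1})$. The quenched scaling limit is thus the continuum free field with action $\frac12a_k\|\dd A\|^2$.

\begin{Rem}[Sharpness]
The right-hand side of \eqref{eq:main} cannot be replaced by $o(1)$. Indeed, there are at most $CL^d$ simplices w.o.p., and for $j=\lceil2CL^d\rceil$ we have $\lambda_j^k=\infty$ and $\bar\lambda_j^k\le C'$.

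When $d=2$, the exponent is also sharp for each fixed $j$. After rescaling to the unit torus, the processes with parameters $L$ and $L+1$ differ only through the laws of their numbers of points. These are Poisson laws with means $L^2$ and $(L+1)^2$, whose total variation distance stays bounded away from one. The corresponding values of $\bar\lambda_j^k$ differ by the factor $(1+L^{-1})^2$. Hence $\lambda_j^k/\bar\lambda_j^k-1$ cannot be $o(L^{-1})$ in probability.

For $d\ge3$ and fixed $j$, we do not claim that the eigenvalue rate is optimal. Boundaries, curved manifolds and nonuniform intensities are not covered by the present analysis.
\end{Rem}

\begin{Rem}[Lifting and duality]
The curl-preserving lifting originates in \citet{Monk}. Its combination with commuting operators and with an adjoint problem, as in Lemma~\ref{lem:lift} and in the first step of the proof of Theorem~\ref{th:eigval}, follows \citet[\S4--5]{EG}; see also \cite{AFW}. In the finite element setting, the discrete inner product is the restriction of the continuous one. No such relation holds here, and \eqref{eq:adj} is its substitute.
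\end{Rem}

\end{document}
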